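\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Search}{\mathit{search}}
\newcommand{\scan}{\mathit{scan}}
\newcommand{\trial}{\mathit{trial}}
\newcommand{\key}{\mathit{key}}
\newcommand{\hop}{\mathit{hop}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}

\title{Fast Weighted Shortest Paths with $O(n)$ Bits and with Fewer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A breadth-first search of a read-only graph with $n$ vertices and $m$ edges can be carried out in linear time with $O(n)$ bits of working memory, because it needs to remember only a color for each vertex. Dijkstra's algorithm needs a number for each vertex, and comparable bounds for weighted shortest paths were known only for sparse graphs. We give two deterministic algorithms that compute all distances from a source, together with a shortest-path tree, in an arbitrary directed graph with polynomially bounded nonnegative integer weights. The first uses $O(n)$ bits and runs in $(n+m)\log n\,(\log\log n)^{O(1)}$ time. The second, given a parameter~$k$, uses $O(n/k)$ bits and runs in $(n+m)\cdot 2^{O((\log k+\log\log n)^2)}$ time. Thus shortest paths can be found in almost linear time with $o(n)$ bits, and for every fixed $\epsilon>0$ in $O((n+m)n^\epsilon)$ time with $n/2^{\Omega(\sqrt{\log n})}$ bits. The latter space bound has the form of the best one known for directed reachability in polynomial time, and for weighted graphs it was previously attained only with a polynomial of high degree. The second algorithm rests on a data structure that stores the distances from the source in $O(n/k)$ bits and recovers any one of them by inspecting a small part of the graph.

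\smallskip\noindent
{\bf Keywords.} Graph algorithms, space efficiency, shortest paths, Dijkstra's algorithm, time-space tradeoffs, read-only memory.
\end{abstract}

\section{Introduction}
\label{sec:intro}

When a graph is kept in read-only storage, an algorithm may get by with a working memory much smaller than the graph. One would like to know how small the memory can be before the algorithm becomes substantially slower. For breadth-first search (BFS) this question has been studied in detail. Elmasry, Hagerup and Kammer~\cite{ElmHK15} achieved linear time with $O(n)$ bits on $n$-vertex graphs. Successive improvements to the choice dictionary, the data structure that holds the state of the search \cite{BanCR16,HagK16,Hag18}, then led to linear time with $n\log_2 3+O((\log n)^2)$ bits~\cite{Hag19}. All of these algorithms exploit that a BFS can be run with a constant number of states per vertex. This paper treats the weighted problem, for which no such description of the state is at hand.

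\begin{definition}
An input to the \emph{shortest-path problem} consists of a simple directed graph $G=(V,E)$ with $V=\{0,\ldots,n-1\}$ and $|E|=m$, a source $s\in V$, and a nonnegative integer weight $w(e)=n^{O(1)}$ for each $e\in E$. The task is to output every vertex $v$ reachable from $s$, together with its distance from $s$ and, if $v\neq s$, its parent in a shortest-path tree rooted at~$s$.
\end{definition}

We work on a word RAM with words of $\Theta(\log n)$ bits. The input is read-only, the output is write-only, and space bounds refer to the working memory. Each vertex has an array of its outgoing edges and an array of its incoming edges, in arbitrary order. In Sections \ref{sec:store} and~\ref{sec:sub} we also assume \emph{cross pointers} between the two entries of each edge; if the arrays are sorted, binary search can take their place. Logarithms are binary, and $n$ is assumed to exceed a suitable constant.

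Dijkstra's algorithm~\cite{Dij59} stores the distances and so uses $\Theta(n\log n)$ bits. One can instead store the tree, by recording for each vertex the position of its tree edge in its array, and recompute distances when they are needed. This takes $\Theta(n\log(2+m/n))$ bits, which is no saving once $m\ge n^{1+\Omega(1)}$. The shortest-path bounds of Elmasry, Hagerup and Kammer~\cite{ElmHK15} come close to $O(n)$ bits and the unrestricted running time only for sparse graphs.

Below $n$ bits, the benchmark is the algorithm of Barnes, Buss, Ruzzo and Schieber~\cite{BarBRS98}, which decides directed reachability in polynomial time with $n/2^{\Theta(\sqrt{\log n})}$ bits. Chakraborty, Datta and Shandilya~\cite{ChaDS26} recently obtained the same space bound for weighted distances. Their result allows negative weights and holds even for catalytic memory, but their algorithm loops over more than $n^{12}$ seeds. Fast algorithms with sublinear space are known for undirected connectivity (see Kosowski~\cite{Kos13}), but the random walks behind them do not yield exact distances.

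We show that neither the distances nor the tree need to be stored. In Section~\ref{sec:linear} we solve the shortest-path problem with $O(n)$ bits in $(n+m)\log n\,(\log\log n)^{O(1)}$ time, which is within a factor of $(\log\log n)^{O(1)}$ of the bound for Dijkstra's algorithm with a binary heap. In Sections \ref{sec:store} and~\ref{sec:sub} we solve it with $O(n/k)$ bits in $(n+m)\cdot2^{O((\log k+\log\log n)^2)}$ time. Both algorithms are deterministic. To our knowledge, they are the first for general weighted graphs that run in near-linear time with $O(n)$ bits and in almost linear time with $o(n)$ bits, respectively. We do not improve on the space bound of~\cite{BarBRS98} for polynomial time. Our contribution is that space bounds of this form are compatible with weights and with a running time close to linear.

The two algorithms use different ideas. The first partitions the finished vertices into a constant number of classes, each of which contains shortest paths to all of its members. The distances in a class can then be recomputed by a recursive call on a problem of half the size, and only the partition is stored. The second stores the distances of a small sample of the vertices. The sample rules out all but a few candidates for each tree edge. We square the graph of candidates, rule out edges again, and repeat.

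Several ingredients are known. Running Dijkstra's algorithm in phases with a truncated priority queue is the ``phased Dijkstra'' of Blelloch et al.~\cite{BleFGGS16}. Storing the vertices of one residue class of depths and bridging the gaps by repeated squaring follows \cite{BarBRS98} and ultimately Savitch~\cite{Sav70}. Using a sample to discard edges or constraints is familiar from Karger, Klein and Tarjan~\cite{KarKT95} and Clarkson~\cite{Cla95}, and our greedy choice of the sample is in the spirit of Kleitman and Winston~\cite{KleW82}. We also use multi-pass selection (cf.~\cite{MunP80}), polynomial hashing (cf.~\cite{CarW79}) and arrays of variable-length strings (cf.~\cite{BlaB08}), in simple forms that are described where they are needed.

Throughout the paper we replace every weight $w(e)$ by $n\,w(e)+1$, and $d(v)$ denotes the distance from $s$ to $v$ under the new weights. All weights are now positive, and a shortest path under the new weights is also shortest under the old ones. The original distance of $v$ is $\lfloor d(v)/n\rfloor$, and every shortest path to $v$ has exactly $\hop(v)=d(v)\bmod n$ edges. An edge $(u,v)$ is \emph{tight} if $d(u)+w(u,v)=d(v)<\infty$. Any choice of one tight incoming edge for each reachable $v\neq s$ is a shortest-path tree.

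The \emph{key} of a vertex $v$ with $d(v)<\infty$ is $\key(v)=n\,d(v)+v$. Keys are distinct and increase along tight edges. A \emph{ball} is the set of all vertices whose keys are at most some threshold $\theta\le\infty$. A tight edge that ends in a ball also begins in it.

\section{Shortest Paths with $O(n)$ Bits}
\label{sec:linear}

This section is devoted to the following result.

\begin{theorem}
\label{thm:linear}
The shortest-path problem can be solved in $(n+m)\log n\,(\log\log n)^{O(1)}$ time with $O(n)$ bits of working memory.
\end{theorem}

\subsection{Instances and Closed Sets}

The recursion needs a more general problem. An \emph{instance} is a triple $(A,w,b)$, where $A\subseteq V$, $w$ assigns positive integer weights to the edges of $G$, and $b$ assigns to each vertex an \emph{initial value} that is a nonnegative integer or~$\infty$. The \emph{cost} of a path $(v_0,\ldots,v_t)$, where $t\ge0$, is $b(v_0)$ plus the total weight of its edges. For $v\in B\subseteq A$, let $d_B(v)$ be the least cost of a path that ends in $v$ and has all of its vertices in~$B$.

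In this section we write $d$ for $d_A$ and define keys, tight edges and balls within $A$ in terms of this function. A path in $A$ that ends in $v$ and has cost $d(v)<\infty$ is \emph{optimal}. Keys increase along an optimal path, so its vertices in any given ball form a prefix of the path.

We always have $d_B\ge d$ on $B$. Call $B$ \emph{closed} if $d_B(v)=d(v)<\infty$ for all $v\in B$. A union of closed sets is closed. Because weights are positive, a set $B$ on which $d$ is finite is closed if every $v\in B$ has $b(v)=d(v)$ or is entered by a tight edge from~$B$.

To \emph{pin} a vertex $z\in A$ with $d(z)<\infty$ means to replace $b(v)$ by $\min\{b(v),d(z)+w(z,v)\}$ for every edge $(z,v)$. This leaves $d$ unchanged and does not increase any $d_B$, so closed sets stay closed. We represent a pin by the pair $(z,d(z))$. If $B$ is closed, then the instances $(B,w,b)$ and $(A,w,b)$ have the same distances on~$B$. Hence a pin in the former is also a pin in the latter, and a subset of $B$ that is closed in the former after some pins is closed in the latter after the same pins.

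Let $N_0$ be the smallest power of~2 larger than $n$, let $N_i=N_0/2^i$, and take $h=\lceil\log\log\log n\rceil$, so that $N_h=\Theta(n/\log\log n)$. For $i=0,\ldots,h$ we describe a deterministic procedure $\Search_i$ with the following specification.

\begin{quote}
Given an instance, $\Search_i$ determines a ball $D$ that has at least $N_i$ vertices or contains all vertices of finite distance. It also determines a list of pins in $D$ and a partition of $D$ into $O(\log n)$ \emph{classes} of at most $N_i/8$ vertices each, all of which are closed after these pins. It reports the pins and, in arbitrary order, every $v\in D$ together with $d(v)$ and the number of its class.
\end{quote}

Instances are passed as subroutines that evaluate $w$, $b$ and membership in~$A$. The caller consumes the reports as they are produced, and it can see them again by repeating the call.

\subsection{The Bottom Level}
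\label{subsec:bottom}

Let $S=\lceil n/\log n\rceil$, so that $3S\le N_h/8$ and $O(S)$ words fit in $O(n)$ bits. The procedure $\Search_h$ starts with $D=\emptyset$ and a single empty class. It proceeds in \emph{phases}, each of which adds to $D$ the next $S$ vertices in the order of keys, or all remaining ones if there are fewer. It stops when $|D|\ge N_h$ or a phase adds fewer than $S$ vertices. Between phases, every class is closed and has at most $3S$ vertices.

A phase uses a priority queue $Q$ of at most $S$ vertices with tentative distances, ordered by the corresponding tentative keys. To \emph{offer} a finite value $x$ to $v\in A\setminus D$ means to insert $v$ with the value $x$ or, if $v$ is present with a larger value, to lower that value to~$x$. If $Q$ then has more than $S$ entries, the entry with the largest key is discarded. A phase consists of three steps.

\begin{enumerate}
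\item Offer $b(v)$ to every $v\in A\setminus D$ with $b(v)<\infty$. Then treat the classes one at a time. Run Dijkstra's algorithm within the class, which yields the true distances because the class is closed. For every edge $(u,v)$ from the class to $A\setminus D$, offer $d(u)+w(u,v)$ to~$v$.
\item Do the following $S$ times or until $Q$ is empty. Remove the vertex $u$ with the smallest key from $Q$, add it to $D$, and make the offers along its outgoing edges. Put $u$ in the class of the vertex that offered its final value, or in the first class if that value was $b(u)$.
\item Split every class with more than $3S$ vertices, as described below.
\end{enumerate}

Let $v_1,\ldots,v_t$, where $t\le S$, be the vertices that the phase should add. No offer is smaller than the true distance. An entry that holds $v_j$ with its true distance is therefore never discarded, since this would require $S$ vertices with smaller keys outside the old ball. By the time $v_1,\ldots,v_{j-1}$ have been removed, $v_j$ has been offered its true distance, either as $b(v_j)$ or along a tight edge. By induction, Step~2 removes exactly $v_1,\ldots,v_t$, with their true distances. Each new vertex $v$ has $b(v)=d(v)$ or a tight edge from its own class, so the classes remain closed.

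To split a class of size $t$, where $3S<t\le4S$, compute a forest of tight edges that spans the class and whose roots $v$ satisfy $b(v)=d(v)$. If some tree has more than $t/2$ vertices, choose a deepest vertex $z$ whose subtree has more than $t/2$ vertices. Pin $z$ and cut the edges from $z$ to its children. Now every tree is closed and has at most $(t+1)/2\le 2t/3$ vertices. The trees can be divided between two classes of sizes between $t/3$ and $2t/3$: use a tree with at least $t/3$ vertices as one class if there is one, and otherwise collect trees until that size is reached. Both new classes have between $S$ and $3S$ vertices. As classes shrink only when they are split, the numbers of classes and of pins are $O(N_h/S)=O(\log n)$.

After the last phase, one more run of Dijkstra's algorithm in each class produces the reports.

We keep $D$ as a bit vector. Each class is stored as a sorted list, represented by self-delimiting codes of the differences between consecutive elements. A class of at most $4S$ vertices then fits in $O(S\log(n/S))=O(S\log\log n)$ bits, and all classes together fit in $O(N_h\log\log n)=O(n)$ bits. The lists are rewritten once per phase.

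All other data occupy $O(S)$ words. To look up a vertex among $O(S)$ stored ones, we use a balanced search tree for each range of $\lceil\log n\rceil$ consecutive vertices. For sorting and for priority queues we use the deterministic linear-space structure of Thorup~\cite{Tho98}, which supports insertion, deletion and finding the minimum of word-sized integers in $O((\log\log n)^2)$ amortized time. A second copy with reversed order provides the maximum.

There are $O(\log n)$ phases. Each of them performs $O(n+m)$ operations on these structures, evaluates $w$ and membership in $A$ at most $O(n+m)$ times, and evaluates $b(v)$ a constant number of times for each~$v$.

\subsection{The Upper Levels}
\label{subsec:upper}

Let $i<h$, and take $M=N_i/8$ and $q=M/32$. Then $N_{i+1}=4M$. By a \emph{subcall} we mean a call of $\Search_{i+1}$. A subcall on an instance with fewer than $4M$ vertices reports all vertices of finite distance, and its classes have at most $M/2$ vertices each.

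The procedure $\Search_i$ maintains a ball $D$, initially empty, and a partition of $D$ into 18 closed, possibly empty classes $D_1,\ldots,D_{18}$ of at most $M$ vertices each. As long as $|D|<N_i$, it executes a \emph{round} of three steps. In the following, $b$ includes the pins that the current call has made so far.

\paragraph{Step 1: Finding the next vertices.}
For $c=1,\ldots,18$, let $A_c=D_c\cup(A\setminus D)$. In the instance $(A_c,w,b)$, let $\theta_c$ be the $q$th smallest key of a vertex outside $D$, and let $\theta_c=\infty$ if fewer than $q$ such vertices have finite distance. Since $|D_c|+q\le4M$, a subcall on this instance reports the $q$ smallest such keys, or all of them if there are fewer. Keys have $O(\log n)$ bits, so $\theta_c$ can be found with a constant number of subcalls. Each of them uses $\lceil\sqrt n\,\rceil$ counters to determine the next digit of $\theta_c$ to base $\lceil\sqrt n\,\rceil$.

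Let $\theta=\min_c\theta_c$. With one more subcall for each $c$, mark the set $X$ of those vertices in $A\setminus D$ that have a key of at most $\theta$ in at least one of the 18 instances. We have $|X|\le18q\le M$, and $|X|\ge q$ unless $\theta=\infty$.

An optimal path to a vertex $v\in A\setminus D$ consists of a possibly empty part in $D$ followed by a part outside~$D$. The first part can be replaced by an optimal path within the class of its last vertex. Hence $d(v)=\min_c d_{A_c}(v)$, and $D\cup X$ is exactly the ball with threshold~$\theta$. If $\theta=\infty$, this ball contains all vertices of finite distance, and we make the round the last one. For $v\in X$, the second part of the path lies in $X$, so that
\[
 d(v)=\min_c\delta_c(v),\qquad\text{where }\delta_c=d_{D_c\cup X}.
\]

\paragraph{Step 2: Assigning them to classes.}
For each $v\in X$ we compute the least $c$ with $\delta_c(v)=d(v)$, denoted by $c(v)$. There is no room to store the values $\delta_c(v)$, so we let a subcall compare them.

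For $c<c'$, consider the instance on $D_c\cup D_{c'}\cup X$ with initial values $2b$ and weights $2w$, except that each edge from $D_{c'}$ to $X$ has its weight increased by~1. It has at most $3M$ vertices. We claim that the distance of $v\in X$ in this instance is
\begin{equation}
\label{eq:parity}
 \min\{2\delta_c(v),\;2\delta_{c'}(v)+1\}.
\end{equation}
To see this, consider a path to $v$ that meets $D$, and let $u$ be its last vertex in~$D$. The part up to $u$ costs at least $2d(u)$ and can be replaced by a path of cost $2d(u)$ within the class of~$u$. So it suffices to consider paths that lie in $X$ or pass from a single class to $X$ exactly once, and the same is true in the definitions of $\delta_c$ and $\delta_{c'}$. Such a path costs twice its original cost, plus~1 if it begins in $D_{c'}$. This proves the claim.

By~\eqref{eq:parity}, the subcall reports $v$ with an odd distance exactly if $\delta_{c'}(v)<\delta_c(v)$. Initialize $c(v)$ to~1 for all $v\in X$. For $c'=2,\ldots,18$ and each $c<c'$, make the subcall for $c$ and $c'$, and set $c(v):=c'$ for every $v$ that currently has $c(v)=c$ and is reported with an odd distance. At the end, $c(v)$ has the desired value.

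Now add every $v\in X$ to the class $D_{c(v)}$. To see that the classes remain closed, let $c=c(v)$ and take an optimal path to $v$ that begins with a possibly empty part in the old class $D_c$ and continues in~$X$. Every vertex $u\in X$ on the path has $\delta_c(u)=d(u)$. If $\delta_{c''}(u)=d(u)$ held for some $c''<c$, the rest of the path would give $\delta_{c''}(v)=d(v)$, contrary to the choice of~$c$. Thus $c(u)=c$, and the path lies in the enlarged class.

\paragraph{Step 3: Rebalancing.}
The classes now have at most $2M$ vertices each, and $|D|<9M$. Make a subcall on $(D_c,w,b)$ for each $c$. Together the subcalls partition $D$ into $O(\log n)$ subclasses of at most $M/2$ vertices, which are closed after the reported pins. Count the sizes of the subclasses and pack them into bins of capacity $M$, opening a new bin only when a subclass does not fit in the current one. Every bin except the last receives more than $M/2$ vertices, so at most 18 bins are used. Repeat the subcalls to record the bin of every vertex. Then adopt the reported pins and let the bins be the new classes.

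\medskip
There are at most $N_i/q+1=257$ rounds. After the last one, $\Search_i$ makes a subcall on each class and passes on the reported distances, together with its own class numbers and pins. This meets the specification, and the total number of subcalls is bounded by an absolute constant~$C$.

\subsection{The Storage Scheme and the Running Time}

We call $\Search_0$ on the instance $(V,w,b)$ with $b(s)=0$ and $b(v)=\infty$ for $v\neq s$. Since $N_0>n$, all reachable vertices are reported. The total number of calls is $O(C^h)=(\log\log n)^{O(1)}$, and at most one call is active on each level. Every call has $O(C^h\log n)$ pins, which it keeps in a balanced search tree. Weights at most double, up to an added~1, from one level to the next. If $\beta$ bounds the finite initial values passed to a call and $W$ bounds its weights, its subcalls receive finite initial values of at most $2(\beta+nW)$. All numbers therefore have $O(\log n)$ bits.

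An active call on level $i<h$ needs a constant number of bits for each of the fewer than $2N_i$ vertices in its set $D\cup X$. We cannot afford a full array for each level, so all levels share one structure. The \emph{record} of a vertex lists, for every level $i<h$ on which the vertex belongs to $D\cup X$, the number $i$ in unary followed by the bits in question. A record has $O(h^2)=O(\log\log n)$ bits, and the total length of the records is $O(\sum_i(i+1)N_i)=O(n)$.

The records of $\lceil\log n\rceil$ consecutive vertices are concatenated with separators and stored in a linked list of equal-sized chunks of $\Theta(\log n)$ bits. Chunks are allocated from a free list, and all of them together occupy $O(n)$ bits. A list has $O(\log\log n)$ chunks. Using tables of $o(n)$ bits to count and locate the separators in a chunk, we can read a record, or change it and rewrite its list, in $(\log\log n)^{O(1)}$ time. A call erases its entries before it returns. The counters and pins of all active calls take $o(n)$ bits, and only one call of $\Search_h$ is active. The total space is thus $O(n)$ bits.

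The instance of a call is evaluated by following its definition through the active calls. Membership in $A$ and the weight of an edge are obtained from $O(h)$ accesses to records. To evaluate $b(v)$, we scan the incoming edges of $v$ once per level and look up their tails among the pins of that level. This takes $(\log\log n)^{O(1)}$ time per incoming edge and per evaluation. By Subsection~\ref{subsec:bottom}, a call of $\Search_h$ therefore runs in $(n+m)\log n\,(\log\log n)^{O(1)}$ time. A call on a higher level spends $n(\log\log n)^{O(1)}$ time outside of its subcalls. Multiplying by the number of calls gives the time bound of Theorem~\ref{thm:linear}.

It remains to output the parents. The final reports of $\Search_0$ originate in a chain of final subcalls, each made on a closed class and with unchanged weights. All distances and pins along the chain are therefore true distances from~$s$. In the last run of Dijkstra's algorithm on level~$h$, a vertex $v\neq s$ receives its distance either along an edge within its class or from $b(v)$, that is, along an edge from a pinned vertex. In both cases the edge is tight, and we pass its tail along with the report. This completes the proof of Theorem~\ref{thm:linear}.

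If the vertices are wanted in the order of their distances, we can run the algorithm $O(\log n)$ times and collect in each run the $S$ smallest keys that have not yet been output.

\section{Storing Distances in $o(n)$ Bits}
\label{sec:store}

From now on $d$ again denotes the distance from~$s$. Let $k$ be an integer with $1\le k\le n^\gamma$, where $\gamma>0$ is a sufficiently small constant. Take $\ell=\lceil\log n\rceil$, let $K$ be the smallest power of~2 with $K\ge k\ell^4$, and let $\Delta=\max\{1,\lceil m/n\rceil\}$. The constant $\gamma$ is chosen so that $K^4\le n$ and so that all space terms of the form $K^{O(1)}$ below are $O(n/k)$. Sets of vertices with associated values are kept in balanced search trees, whose access times are absorbed in factors of $K^{O(1)}$.

An \emph{oracle} for a ball $D$ is a procedure that, given $v\in V$, returns $d(v)$ if $v\in D$ and otherwise states that $v\notin D$.

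\begin{theorem}
\label{thm:store}
Given an oracle for a nonempty ball $D$, we can construct a data structure of $O(n/k)$ bits that, with access only to $G$, implements an oracle for $D$ in $\Delta K^{O(\log K)}$ time per call. The construction makes $nK^{O(1)}$ calls of the given oracle and takes $(n+m)K^{O(\log K)}$ additional time. Both the construction and the calls work with $O(n/k)$ bits.
\end{theorem}

It is essential that the new oracle does not depend on the given one once it has been built.

\subsection{Short Lists of Candidates}

The main tool concerns a bipartite graph whose two sides are called \emph{rows} and \emph{columns}. Every column has an unknown number, and we look for the edges that are best in their rows. The lemma says that if the numbers of a few well-chosen columns are known, every other column can list its candidates without knowing its own number.

\begin{lemma}
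\label{lem:lists}
Let $1\le\Delta'\le n$ be an integer. Consider a bipartite graph with $n$ rows, $n$ columns and at most $n\Delta'$ edges, without parallel edges, given by adjacency arrays with cross pointers. Let every edge $e$ have an integer cost $c(e)$, and let $y$ be an integer function on a set $Y$ of columns, all of these numbers having $O(\ell)$ bits. Define the \emph{value} of an edge $e$ at a column $v\in Y$ as $y(v)+c(e)$. Suppose that the pairs $(v,y(v))$ with $v\in Y$ can be enumerated.

Using $K^{O(1)}$ enumerations, $n\Delta'K^{O(1)}$ further steps and $O(n\ell^3/K)+K^{O(1)}$ bits, we can compute a set $R\subseteq Y$ of $O(n\ell^2/K)$ columns with the following property. From the graph and the restriction of $y$ to $R$, we can compute for any column $v$, in $\Delta'K^{O(1)}$ steps and with $K^{O(1)}$ further bits, a list $\Lambda(v)$ of at most $K^2$ edges at~$v$. If $v\in Y\setminus R$, then $\Lambda(v)$ contains every edge $e$ at $v$ whose value is smaller than the values of all edges between the row of $e$ and~$R$.
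\end{lemma}

Here an access to an adjacency array counts as one step.

\begin{proof}
Replace $y(v)$ by $n\,y(v)+v$ and $c(e)$ by $n\,c(e)$. This preserves strict inequalities between values and makes the values in each row distinct. Imagine the array of each row padded with dummy entries to the smallest power of~2 that is at least its length and at least $\Delta'$. The total padded length $P$ is at most $4n\Delta'$. A \emph{$\lambda$-block} is an aligned interval of $2^\lambda$ entries in a padded array. There are at most $P/2^\lambda$ such blocks, and none for $\lambda>\ell+1$.

For a column $v$ and an integer $x$, thought of as a guess for $y(v)$, the procedure $\scan(v,x)$ treats each edge $e$ at $v$ as follows. For $\lambda=0,1,\ldots$, it inspects the $\lambda$-block that contains~$e$. It \emph{rejects} $e$ and moves on to the next edge as soon as a block contains an edge whose column is in $R$ and whose value is at most $x+c(e)$. If the whole array has been inspected without a rejection, it \emph{accepts}~$e$. The \emph{work} of the scan is the total length of the blocks inspected. Increasing $x$ or enlarging $R$ can neither increase the work nor enlarge the set of accepted edges. Every accepted edge contributes at least $\Delta'$ to the work.

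Say that an edge $e$ at $v\in Y$ \emph{survives} level $\lambda$ if $\scan(v,y(v))$ inspects its $\lambda$-block and does not reject it there. Let $\sigma_\lambda$ be the number of such edges. The scans $\scan(v,y(v))$ for all $v\in Y$, if each edge is followed only up to level $\lambda$, have a total work of at most
\begin{equation}
\label{eq:work}
 P+\sum_{\mu<\lambda}2^{\mu+1}\sigma_\mu .
\end{equation}
Let $p$ be a prime with $K\le p\le2K$, and take $t=\lfloor p/\ell\rfloor$. We first choose $R$ so that
\begin{equation}
\label{eq:goal}
 \sigma_\lambda\le 4tP/2^\lambda\qquad\text{for all }\lambda.
\end{equation}

For a column $v$, let $f_v$ be the polynomial over $\mathbb F_p$ whose coefficients are the digits of $v$ to base~$p$. Its degree is less than~$\ell$. For $\xi,a\in\mathbb F_p$, define the \emph{group} $\{v\in Y\mid f_v(\xi)=a\}$. A group has at most $\lceil n/p\rceil$ members, since the last digit of a member is determined by its other digits. If $\xi$ and $a$ are chosen uniformly at random, the group contains a given element of $Y$ with probability $1/p$, and two given elements with probability at most $\ell/p^2$. It therefore meets a given set of $t$ elements of $Y$ with probability at least
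\[
 \frac tp-\frac{t^2\ell}{2p^2}\ge\frac t{2p}\ge\frac1{4\ell}.
\]

Start with $R=\emptyset$, and establish~\eqref{eq:goal} for $\lambda=0,1,\ldots$ in turn. It holds for $\lambda=0$, and enlarging $R$ never invalidates it. When level $\lambda\ge1$ is reached, we have $\sigma_\lambda\le\sigma_{\lambda-1}\le8tP/2^\lambda$.

As long as~\eqref{eq:goal} fails for $\lambda$, at least half of the survivors lie in $\lambda$-blocks with at least $2t$ survivors. In such a block, consider the $t$ survivors of smallest value, whose columns are distinct. If one of these columns is added to $R$, at least half of the survivors in the block cease to survive. Adding a random group to $R$ thus decreases $\sigma_\lambda$ by at least $\sigma_\lambda/(16\ell)$ in expectation. We try all $p^2$ groups and add the best one. After $O(\ell)$ such additions, \eqref{eq:goal} holds for~$\lambda$.

Trying a group takes one enumeration to obtain $y$ on the group and a second one to count the survivors. Since~\eqref{eq:goal} holds on the lower levels, the work~\eqref{eq:work} of the count is $O(\ell tP)=O(KP)$. Altogether $O(\ell^2)$ groups are added, so $|R|=O(n\ell^2/K)$.

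By \eqref{eq:work} and~\eqref{eq:goal}, the complete scans $\scan(v,y(v))$ for $v\in Y$ now have a total work of $O(Kn\Delta')$. Hence only $O(n/K)$ of them have a work above $K^2\Delta'$. We find the columns concerned with one more enumeration and add them to~$R$. Afterwards the work of $\scan(v,y(v))$ is at most $K^2\Delta'$ for every $v\in Y\setminus R$.

To compute $\Lambda(v)$, use binary search over the range of possible values of $y$ to find the smallest $x$ for which the work of $\scan(v,x)$ is at most $K^2\Delta'$. Each scan is aborted when it is about to exceed this bound. Let $\Lambda(v)$ consist of the edges accepted by $\scan(v,x)$, and let it be empty if there is no such~$x$. Then $|\Lambda(v)|\le K^2$. If $v\in Y\setminus R$, we have $x\le y(v)$. Hence $\Lambda(v)$ contains all edges accepted by $\scan(v,y(v))$, and these include the edges required by the lemma.
\end{proof}

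\subsection{A Sequence of Implicit Graphs}

We now begin the proof of Theorem~\ref{thm:store}. Choose $a\in\{0,\ldots,K-1\}$ so that at most $n/K$ vertices $v\in D$ have $\hop(v)\equiv a\pmod K$, and let $\rho(v)=(\hop(v)-a)\bmod K$.

For $j=0,\ldots,\log K$ we define a weighted simple directed graph $H_j$ on $V$ and a function $b_j$ on~$V$. Neither is stored explicitly. Every edge $(u,v)$ of $H_j$ stands for a walk in $G$ from $u$ to $v$ with exactly $2^j$ edges, and its weight $w(u,v)$ is the weight of that walk. In particular $d(v)\le d(u)+w(u,v)$, and tight edges are defined as in~$G$. We will have $b_j(v)\ge d(v)$ for all $v\in V$, and we call $b_j$ \emph{exact} at $v$ if equality holds. The following invariant is maintained.

\begin{quote}
$(*_j)$\quad If $v\in D$ and $b_j$ is not exact at $v$, then $v$ has a tight incoming edge in $H_j$, and $\rho(v)\ge2^j$.
\end{quote}

Let $H_0=G$. Store $d(v)$ for $v=s$ and for all $v\in D$ with $\rho(v)=0$. Let $b_0(v)=d(v)$ for these vertices and $b_0(v)=\infty$ for all others. Then $(*_0)$ holds. The graph $H_j$ will have at most $n\Delta_j$ edges, where $\Delta_0=\Delta$ and $\Delta_j=K^4$ for $j\ge1$. We pass from $j$ to $j+1$ in two steps.

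\paragraph{Step 1: Discarding edges.}
Let $Y$ be the set of vertices in $D$ with a tight incoming edge in~$H_j$. For $v\in Y$, let $\pi(v)$ be the smallest tail of such an edge, and call $(\pi(v),v)$ the \emph{tree edge} of~$v$. Note that $\pi(v)\in D$. View $H_j$ as a bipartite graph between tails and heads, with the costs $c(u,v)=n\,w(u,v)+u$. We apply Lemma~\ref{lem:lists} twice with $\Delta'=\Delta_j$.

In the first application, the tails are the columns, and $y(u)=n\,d(u)$ for $u\in D$. Consider the row of a vertex $v\in Y$. Its tree edge has the value $n\,d(v)+\pi(v)$. Every other edge $(u,v)$ with $u\in D$ has a larger value, because it is not tight or has $u>\pi(v)$. We obtain a set $R^\out\subseteq D$ and lists $\Lambda^\out$ such that
\begin{equation}
\label{eq:out}
 (\pi(v),v)\in\Lambda^\out(\pi(v))\qquad\text{if $v\in Y$ and $\pi(v)\notin R^\out$.}
\end{equation}

In the second application, the heads are the columns, and $y(v)=-n\,d(v)-\pi(v)$ for $v\in Y$. An edge $(u,v)$ with $u\in D$ and $v\in Y$ has the value
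\[
 -n\,d(u)+n\bigl(d(u)+w(u,v)-d(v)\bigr)+\bigl(u-\pi(v)\bigr).
\]
This equals $-n\,d(u)$ if $(u,v)$ is the tree edge of $v$, and it is larger otherwise. We obtain a set $R^\inn\subseteq Y$ and lists $\Lambda^\inn$. If $u\notin\pi(R^\inn)$, no edge from $u$ to $R^\inn$ is a tree edge, and so
\begin{equation}
\label{eq:in}
 (\pi(v),v)\in\Lambda^\inn(v)\qquad\text{if $v\in Y\setminus R^\inn$ and $\pi(v)\notin\pi(R^\inn)$.}
\end{equation}

Call a vertex \emph{heavy} if its indegree in $H_j$ exceeds $K\Delta_j$. There are at most $n/K$ heavy vertices. Let $Z$ be the union of $R^\out$, $R^\inn$, $\pi(R^\inn)$ and the set of heavy vertices in~$D$. Then $Z\subseteq D$ and $|Z|=O(n\ell^2/K)$. We store $d$ on $Z$, as well as the two sets $R^\out$ and $R^\inn$ with their values of~$y$. Define $b'(v)$ as the minimum of

\begin{itemize}
\item $b_j(v)$;
\item $d(v)$, if $v\in Z$;
\item $d(z)+w(z,v)$ for all edges $(z,v)$ of $H_j$ with $z\in Z$, if $v$ is not heavy.
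\end{itemize}

Let $H'$ consist of those edges $(u,v)$ of $H_j$ that belong to both $\Lambda^\out(u)$ and $\Lambda^\inn(v)$. All indegrees and outdegrees in $H'$ are at most $K^2$, and $b'\ge d$.

The invariant $(*_j)$ holds with $H'$ and $b'$ in place of $H_j$ and~$b_j$. Indeed, suppose that $b'$ is not exact at $v\in D$. Then neither is $b_j$, so $v\in Y$ and $\rho(v)\ge2^j$. Moreover $v\notin Z$, so $v$ is not heavy, and therefore $\pi(v)\notin Z$. By \eqref{eq:out} and~\eqref{eq:in}, the tree edge of $v$ belongs to~$H'$.

\paragraph{Step 2: Squaring.}
Let $H_{j+1}$ have an edge $(u,v)$ whenever $u\neq v$ and $H'$ has a walk of two edges from $u$ to~$v$. Its weight is the least weight of such a walk. Indegrees and outdegrees in $H_{j+1}$ are at most $K^4$. Define
\[
 b_{j+1}(v)=\min\Bigl\{b'(v),\ \min_{(u,v)\in H'}\bigl(b'(u)+w(u,v)\bigr)\Bigr\}\ge d(v).
\]

Suppose that $b_{j+1}$ is not exact at $v\in D$. Then $b'$ is not exact at $v$, so $\rho(v)\ge2^j$ and $H'$ has a tight edge $(u,v)$. We have $u\in D$, and $b'$ is not exact at $u$, since otherwise $b_{j+1}$ would be exact at~$v$. Hence $\rho(u)\ge2^j$, and $u$ has a tight incoming edge in~$H'$. The two tight edges give a tight edge of $H_{j+1}$ into~$v$.

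Furthermore, a shortest path to $u$ followed by the walk represented by $(u,v)$ is a shortest path to $v$, so $\hop(v)=\hop(u)+2^j$. As $\rho(v)\ge2^j$, it follows that $\rho(u)=\rho(v)-2^j$, and thus $\rho(v)\ge2^{j+1}$. This proves $(*_{j+1})$.

\subsection{Answering Queries}

Let $r=\log K$. Since $\rho(v)<2^r$ for all $v\in D$, the invariant $(*_r)$ shows that $b_r$ is exact on all of~$D$. We store the largest key $\theta$ in~$D$. Because $b_r\ge d$ everywhere, a vertex $v$ belongs to $D$ exactly if $n\,b_r(v)+v\le\theta$, and then $d(v)=b_r(v)$. A call of the new oracle therefore amounts to one evaluation of~$b_r$.

Let $\tau_j$ bound the time to evaluate $b_j$ at a vertex or to access an adjacency array of $H_j$, including its length and its cross pointers. We have $\tau_0=K^{O(1)}$. In the passage from $j$ to $j+1$, a list $\Lambda^\out(u)$ or $\Lambda^\inn(v)$ or a value of $b'$ can be computed in $\Delta_jK^{O(1)}\tau_j$ time. The edges of $H'$ at a vertex are found from at most $2K^2+2$ lists. An adjacency array of $H_{j+1}$ is generated in full whenever it is needed, sorted by the other endpoint, and a cross pointer is found by also generating the array at that endpoint. Hence $\tau_{j+1}\le\Delta_jK^{O(1)}\tau_j$, with an exponent independent of $j$, and
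\[
 \tau_j\le\Delta K^{O(j+1)}\qquad\text{for }j=0,\ldots,r.
\]
Each level of the recursion needs $K^{O(1)}$ bits of temporary space, and all numbers have $O(\ell)$ bits. The stored data take $O(n\ell^3/K)$ bits for each $j$, which is $O(n\ell^4/K)=O(n/k)$ bits in total.

We finally consider the construction. The values $a$ and $\theta$ and the data for $b_0$ are obtained with $O(n)$ calls of the given oracle. For each $j$ we must enumerate the triples $(v,d(v),\pi(v))$ with $v\in Y$. To do so, divide $V$ into at most $K$ batches of at most $\lceil n/K\rceil$ consecutive vertices. For each batch, first fetch the distances of its members in~$D$. Then go through all $u\in D$, fetch $d(u)$, and scan the outgoing edges of $u$ in $H_j$ for tight edges into the batch.

One enumeration takes $O(nK)$ oracle calls and $O(nK\Delta_j)$ accesses to $H_j$. By Lemma~\ref{lem:lists}, $K^{O(1)}$ enumerations and $n\Delta_jK^{O(1)}$ further accesses suffice for the passage from $j$ to $j+1$. Since $\Delta_j\tau_j\le\Delta K^{O(\log K)}$ for all $j$ and $n\Delta=O(n+m)$, Theorem~\ref{thm:store} follows.

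\section{Shortest Paths with $o(n)$ Bits}
\label{sec:sub}

We now run Dijkstra's algorithm in phases and apply Theorem~\ref{thm:store} after each phase. A call of the oracle costs more than the average degree, so some care is needed to avoid one call per edge. The notation of Section~\ref{sec:store} remains in force.

\begin{theorem}
\label{thm:sub}
There is a constant $\gamma>0$ such that, for every given integer $k$ with $1\le k\le n^\gamma$, the shortest-path problem can be solved in
\[
 (n+m)\cdot2^{O((\log k+\log\log n)^2)}
\]
time with $O(n/k)$ bits of working memory. The vertices are output in the order of nondecreasing distance.
\end{theorem}

\begin{proof}
Let $S=\lceil n/K\rceil$. At the beginning of a phase we have output the vertices of a ball $D$, initially $\{s\}$, and we have the data structure of Theorem~\ref{thm:store} for~$D$. The phase finds the next $S$ vertices in the order of keys, or all remaining reachable vertices if there are fewer.

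For a threshold $\theta$ no smaller than the keys in $D$, let $X_\theta$ be the set of vertices outside $D$ with keys of at most~$\theta$. We describe a procedure $\trial(\theta)$ that computes $X_\theta$, with distances and parents, if $|X_\theta|\le S$, and that fails otherwise. Say that an edge $(u,v)$ \emph{passes} if
\[
 n\bigl(d(u)+w(u,v)\bigr)+v\le\theta .
\]
The procedure keeps a table $T$ of vertices outside $D$, with tentative distances and parents. To \emph{relax} a passing edge $(u,v)$ with $v\notin D$ means to enter $v$ in $T$ with the value $d(u)+w(u,v)$, or to lower its value accordingly. Every vertex in $T$ belongs to $X_\theta$, so the procedure can fail as soon as $T$ has more than $S$ entries.

First we relax all passing edges from $D$ to $V\setminus D$. We again divide the heads into at most $K$ batches. For each batch, we determine which of its members lie in $D$ and then scan the outgoing edges of all $u\in D$. This takes $O(nK)$ oracle calls.

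Next we \emph{process} the entries of $T$ as in Dijkstra's algorithm, always choosing an unprocessed entry $u$ of smallest tentative key. The entry stays in $T$, and its passing edges $(u,v)$ with $v\notin D$ are relaxed. Every tight edge into $X_\theta$ passes and begins in $D\cup X_\theta$. The usual argument therefore shows that each entry has its true distance when it is processed, and that $T=X_\theta$ at the end unless the procedure fails.

For a passing edge $(u,v)$ with $v\notin T$, we have to decide whether $v\in D$. Follow the cross pointer to the array of incoming edges of~$v$. From there, search outwards, alternating between the two directions, for a passing edge $(u',v)$ whose tail $u'$ is an entry of $T$ that was processed before~$u$. If such an edge exists, then $v\in D$, since otherwise $v$ would have been entered in $T$ when $u'$ was processed. If none exists, call the oracle.

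Only the first search at a vertex $v$ can be unsuccessful, so this causes at most $n$ oracle calls. Suppose that $v$ has indegree~$g$. The starting point of a search is a target for all later searches at~$v$. Thus the searches at $v$ that go to distance $2^j$ or more start at positions that are at least $2^j$ apart, and there are at most $1+g/2^j$ of them. Summing over the $j$ with $2^j\le g$ shows that all searches at $v$ inspect $O(g\ell)$ entries. Altogether, $\trial(\theta)$ makes $O(nK)$ oracle calls, takes $(n+m)K^{O(1)}$ further time and needs $O(S\ell)$ bits in addition to the oracle.

A binary search with $O(\ell)$ trials finds the largest $\theta$, up to a polynomial bound on all keys, for which $\trial(\theta)$ succeeds. Since keys are distinct, $X_\theta$ then has exactly $S$ elements or contains all remaining reachable vertices. We output $X_\theta$ in the order of keys and stop if $|X_\theta|<S$. Otherwise the table $T$ and the old data structure together form an oracle for $D\cup X_\theta$. We apply Theorem~\ref{thm:store} to this oracle and then discard both the table and the old data structure.

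At most two data structures exist at any time, so $O(n/k)$ bits suffice. There are at most $K+1$ phases. Each of them makes $nK^{O(1)}$ oracle calls, at a cost of $\Delta K^{O(\log K)}$ each, and takes $(n+m)K^{O(\log K)}$ further time. The total time is $(n+m)K^{O(\log K)}$, and $\log K=O(\log k+\log\log n)$.
\end{proof}

Choosing $\log k$ as $o(\sqrt{\log n})$, as a small multiple of $\sqrt{\log n}$ or as a large multiple of $\sqrt{\log n}$ gives the following.

\begin{corollary}
\label{cor:sub}
The shortest-path problem can be solved deterministically
\begin{itemize}
\item[(a)] in $(n+m)^{1+o(1)}$ time with $O(n/k)$ bits, for every given $k=2^{o(\sqrt{\log n})}$;
\item[(b)] in $O((n+m)n^\epsilon)$ time with $n/2^{\Omega(\sqrt{\log n})}$ bits, for every fixed $\epsilon>0$;
\item[(c)] in polynomial time with $O(n/2^{\beta\sqrt{\log n}})$ bits, for every fixed $\beta>0$.
\end{itemize}
\end{corollary}

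Part~(c) reproduces the bounds of \cite{BarBRS98} and, for nonnegative weights, of~\cite{ChaDS26}. Any space bound of $n/2^{\omega(\sqrt{\log n})}$ in polynomial time would be new already for reachability, and we leave it open whether one is possible.

The space bound in part~(a) cannot be lowered by a polynomial factor if the vertices are to be output in the order of their distances. On a star centered at $s$, such an algorithm sorts the edge weights. Beame~\cite{Bea91} proved that sorting $n$ polynomially bounded integers from read-only memory requires a product of time and space of $\Omega(n^2)$. Almost linear time therefore requires $n^{1-o(1)}$ bits.

\end{document}
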